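\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newcommand{\E}{{\mathbf E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Zd}{{\mathbb Z}^d}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\eps}{\epsilon}
\def\P{{\mathbf P}}

\begin{document}

\title[The critical contact process in an interacting environment]
{The critical contact process in an interacting, non-monotone environment dies out}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Steif and Warfheimer showed that the critical contact process dies out when its recovery rates are driven by independent two-state Markov chains. We prove this for every finite range background process that couples exponentially fast, and for arbitrary local dependence of the rates on the background. No monotonicity, reversibility or lattice symmetry is assumed. In fact, the survival probability is continuous in all the rates. We also prove a complete convergence theorem. The proofs use no correlation inequality, and they apply to the contact process with stirring as well.
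\end{abstract}

\maketitle

\section{Introduction and main results}

In the contact process of Harris \cite{Harris}, each infected site of $\Zd$ recovers at a constant rate and infects each of its neighbors at another constant rate. Bezuidenhout and Grimmett \cite{BGri} proved that a finite infection dies out at the critical value, and Bezuidenhout and Gray \cite{BGra} extended this to a class of attractive spin systems.

Broman \cite{Broman} let the recovery rate vary in time. Each site carries an independent background chain, which is refreshed at rate $\gamma>0$ to the value $1$ with probability $p$ and to $0$ otherwise. The infection rate is $1$, and the recovery rate is $\delta_0$ or $\delta_1$ according to the background, where $0<\delta_1\le\delta_0$. Our starting point is the main result of \cite{SW}.

\begin{theorem}[Steif and Warfheimer]\label{SW}
In Broman's model, survival at some $p>0$ implies survival at some smaller value of $p$.
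\end{theorem}

Extinction at criticality and complete convergence were proved by Remenik \cite{Rem} for $\delta_0=\infty$, and by Seiler and Sturm \cite{SS} when the background is dynamical percolation. Reitmeier and Seiler \cite{RS} carried out the block construction of \cite{BGri} for monotone models with independent updates. These include the monotone cases of the switching model of \cite{BHR}. For interacting backgrounds, \cite{SS} and \cite{RS} reach the part of the supercritical region where the process dominates a supercritical model with independent updates.

The method of \cite{BGri} rests on positive correlations. These are unavailable when, for example, a background state raises both the infection rate and the recovery rate. They are also unavailable for the contact process with stirring, whose critical behavior is left open by Marchand, Marcovici and Siest \cite{MMS}. We give a proof that does without them.

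Here is the model. Fix a finite set $S$ and an integer $R\ge1$. Put $\Lambda_n=[-n,n]^d\cap\Zd$ and $\Lambda=\Lambda_R$, and call the elements of $S^\Lambda$ \emph{patterns}. A \emph{background map} sends patterns to patterns. An \emph{infection map} $\Gamma$ assigns to each pattern $\psi$ a relation $\Gamma(\psi)\subseteq\Lambda\times\Lambda$. There are finitely many maps, and the parameter $r$ gives each of them a nonnegative rate. For each site and each map we take an independent Poisson process on $\RR$ with that rate, and call its points \emph{marks}. The background $B_t\in S^{\Zd}$ and the infected set $C_t\subseteq\Zd$ evolve as follows.
\begin{itemize}
\item[--] A background mark at $x$ applies its map to the background on $x+\Lambda$.
\item[--] An infection mark at $x$ reads the pattern $\psi$ on $x+\Lambda$. Afterwards $x+y'$, $y'\in\Lambda$, is infected if and only if $x+y$ was infected before for some $y$ with $(y,y')\in\Gamma(\psi)$. Sites outside $x+\Lambda$ are unaffected.
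\end{itemize}
Let $\Delta$ be the diagonal of $\Lambda\times\Lambda$. The relation $\Delta\cup\{(0,z)\}$ is an infection arrow, $\Delta\setminus\{(0,0)\}$ is a recovery, and the graph of a transposition is a stirring move. By using maps that equal $\Delta$ on all patterns but one, we can make the rates of these moves arbitrary functions of the pattern. Variables on edges can be stored at sites.

We write $(B_t^\beta,C_t^{\beta,A})$ for the process started from $(\beta,A)$, and
\[
\alpha_r(\beta,A)=\P_r[\,C_t^{\beta,A}\ne\emptyset\ \ \forall t\ge0\,].
\]
Our first hypothesis is the coupling assumption of \cite{SS}, without the attractiveness and reversibility that accompany it there.
\begin{itemize}
\item[(H1)] There are $C,c>0$ such that $\P_r[\,B_t^\beta(0)\text{ depends on }\beta\,]\le Ce^{-ct}$ for all $t\ge0$.
\end{itemize}
It holds, with the usual choices of maps, for independent irreducible chains and for all finite range attractive spin systems that converge exponentially fast. It implies that the background has a unique invariant law $\pi$.

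Call $z\ne0$ a \emph{growth vector} if some infection map of positive rate contains $\Delta$ and a pair $(y,y+z)$, on some pattern of positive $\pi$-probability. The second hypothesis says only that the infection can spread.
\begin{itemize}
\item[(H2)] There is a growth vector.
\end{itemize}

\begin{theorem}\label{main}
Suppose that $r$ satisfies {\rm(H1)} and {\rm(H2)}, and let $A$ be finite and nonempty.
\begin{itemize}
\item[(a)] Whether $\alpha_r(\beta,A)>0$ depends neither on $\beta$ nor on $A$.
\item[(b)] For every $\beta$, the function $r'\mapsto\alpha_{r'}(\beta,A)$ is continuous at $r$.
\end{itemize}
In particular, survival at $r$ implies survival at all nearby parameters, so the critical process dies out.
\end{theorem}

We say that the process \emph{survives} if the probabilities in (a) are positive. In (b) all rates may be perturbed, including those of the background and those equal to zero. Varying $p$ gives Theorem~\ref{SW}. Taking $S$ to be a single point shows that the critical contact process with stirring dies out, in every dimension and for every stirring rate.

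Neither hypothesis can simply be omitted. Take Broman's model with $p=0$ and $\beta\equiv1$, where $\delta_1$ is a supercritical and $\delta_0$ a subcritical recovery rate. It survives for $\gamma=0$ but for no $\gamma>0$. Without (H2), the case $r=0$ is a counterexample.

Let $\bar\nu$ be the limiting law of the process started from $\pi\times\delta_{\Zd}$. Call the model \emph{symmetric} if the law of $\{C_t\}_{t\ge0}$, started from $\pi\times\delta_{\{0\}}$, is invariant under $x\mapsto-x$.

\begin{theorem}\label{cc}
Assume {\rm(H1)}, and that the unit vectors $\pm e_1,\dots,\pm e_d$ are growth vectors. If the process survives, then $\bar\nu\ne\pi\times\delta_\emptyset$. Moreover, there is $w\in\RR^d$ such that for all $\beta$ and all $A\subseteq\Zd$, the law of $(B_t^\beta,C_t^{\beta,A})$ translated by $-\lfloor wt\rfloor$ converges weakly to
\begin{equation}\label{limit}
\alpha_r(\beta,A)\,\bar\nu+(1-\alpha_r(\beta,A))\,\pi\times\delta_\emptyset .
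\end{equation}
If the model is symmetric, one can take $w=0$.
\end{theorem}

\begin{theorem}\label{equiv}
Assume {\rm(H1)}, and that $\pm e_1,\dots,\pm e_d$ are growth vectors. Suppose that the time reversal of the stationary background can also be built from background maps satisfying {\rm(H1)}. Then the process survives if and only if $\bar\nu\ne\pi\times\delta_\emptyset$, and the convergence to \eqref{limit} holds whether or not it survives.
\end{theorem}

The extra hypothesis holds for reversible backgrounds and for independent irreducible chains. In particular, Theorem~\ref{equiv} answers the question that closes \cite{SW}. For additive systems without a background, Campailla and Swart \cite{CS} prove sharpness of the phase transition, and use it to compare the two notions of survival away from the critical surface.

We take from \cite{BGri} the use of seeds and the comparison with oriented percolation, and from \cite{BGra} the use of a tilted region whose slope is chosen by continuity. The new ingredient is Proposition~\ref{key}, which replaces the correlation inequality. Suppose that a surviving infection were thin, compared with its displacement, at all large scales. It would then move like a random walk. In crossing a distance $ML$ it would have about $M^2$ chances to split at scale $L$, and the two parts would separate to scale $ML$ with probability of order $1/M$. The splitting probability would thus grow from each scale to the next, which is impossible. This count is familiar from the scaling of branching-coalescing walks to the Brownian net \cite{SunS}.

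Section~2 sets up the tools. Theorem~\ref{main} is proved in Section~3, and Theorems~\ref{cc} and \ref{equiv} in Section~4.

\section{Some preliminaries}

From now on $r$ satisfies (H1) and (H2), and $\P=\P_r$. The constants $C,c>0$ may change from line to line.

A \emph{chain} is a right-continuous trajectory in $\Zd$ that moves only as follows. If it is in $x+\Lambda$ when a mark occurs at $x$, then it \emph{meets} that mark, and may jump to any site of $x+\Lambda$. The infection, and information about the background, travel along chains. Counting sequences of marks gives, forwards or backwards in time from a given point,
\begin{equation}\label{count}
\P[\,\text{some chain meets $k$ marks within time }t\,]\le (Ct)^k/k!.
\end{equation}
Hence there is $V\ge1$ such that for all $a\ge0$,
\begin{equation}\label{speed}
\P[\,\text{for some $t$, some chain moves more than $a+Vt$ in time }t\,]\le Ce^{-ca}.
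\end{equation}

There need not be a worst background to restart from. We therefore use only those transmissions that work for every background. Consider an infection mark at $(x,t)$ with map $\Gamma$, and start the background from $\beta$ at a time $s\le t$. Let $\Gamma^s$ be the intersection, over all $\beta$, of the relations that the mark then uses. It increases as $s$ decreases. The mark is \emph{decided from $s$} if the pattern that it reads is the same for all $\beta$. By (H1), a mark at a given point is undecided from $s$ with probability at most $Ce^{-c(t-s)}$.

\begin{defin}
The \emph{cloud} $\xi_{s,t}(A)$ is obtained by starting from $A$ at time $s$ and using $\Gamma^s$ at every infection mark up to time $t$. For large $L$, the \emph{$L$-cloud} $\xi^L_{s,t}(A)$ uses $\Gamma^{s'}$ instead at a mark $(x,t')$. Here $s'$ is the smallest number that is at least $\max(s,t'-\sqrt L)$ and such that all backward chains from $(x+\Lambda)\times\{t'\}$ stay within distance $\sqrt L$ of $x$ during $(s',t']$. We put $\xi^\infty=\xi$, and omit $s$ when it is $0$.
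\end{defin}

Clouds are additive in $A$ and depend only on the marks in $(s,t]$. They are contained in the true infected set, whatever the background at time $s$. They can be restarted: for $L'\le L\le\infty$ and $s\le s'\le t$,
\begin{equation}\label{restart}
A'\subseteq\xi^L_{s,s'}(A)\quad\Longrightarrow\quad\xi^{L'}_{s',t}(A')\subseteq\xi^L_{s,t}(A).
\end{equation}
We use this, together with the strong Markov property of the marks, without further comment. The relation that an $L$-cloud uses at a mark depends only on marks within distance $2\sqrt L$ in space and $\sqrt L$ in time.

Let $z$ be a growth vector, with associated $\Gamma$ and $\psi$. By (H1), for large $t$ there is positive probability that all initial backgrounds have the pattern $\psi$ on $\Lambda$ at time $t$. Only finitely many marks are involved. So some finite sequence of background marks, of positive rates, produces $\psi$ from every background. This sequence followed by $\Gamma$ will be called a \emph{word}. Suppose that a suitable translate of the word occurs, with no other marks nearby at the time. Then, for all large $L$, an $L$-cloud containing $x$ gains $x+z$ and loses nothing there. Any fixed finite list of words occurs in this way in unit time with positive probability.

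The next argument is adapted from the proof of Theorem~1.2 in \cite{SW}.

\begin{lemma}\label{transfer}
Let $\mathcal H$ be a measurable set of trajectories, membership of which is unaffected by changes on bounded time intervals. If $\P[\,C^{\beta,A}\in\mathcal H\,]>0$ for some $\beta$ and some finite $A$, then $\P[\,\xi(F)\in\mathcal H\,]>0$ for some finite $F$.
\end{lemma}

\begin{proof}
Almost surely, for all large $t$, we have $C_t^{\beta,A}\subseteq\Lambda_{t^2/2}$ and every infection mark $(x,t)$ with $x\in\Lambda_{t^2}$ is decided from $0$. This follows from \eqref{speed}, (H1) and the Borel--Cantelli lemma. So there are deterministic $T$ and $F$ such that the following event has positive probability: the process started from $F$ at time $T$ and run with the relations $\Gamma^0$ lies in $\mathcal H$. This event is independent of the infection marks in $(0,T]$. With positive probability none of these touches $F$, and then $\xi_T(F)=F$.
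\end{proof}

Put
\[
\theta=\P[\,\xi_t(\{0\})\ne\emptyset\ \ \forall t\ge0\,].
\]
If $\alpha_r(\beta,A)>0$ for some $\beta$ and some finite $A$, then $\theta>0$ by Lemma~\ref{transfer} and additivity. Conversely, $\alpha_r(\beta,A)\ge\theta$ for all $\beta$ and all nonempty $A$. This proves Theorem~\ref{main}(a).

Assume $\theta>0$, and let $0<\eps\le\theta/4$. The marks are ergodic under translation by $z$. As in H\"aggstr\"om's remark in \cite{SW}, we can therefore choose $n$ so that the cloud of
\[
\Sigma=\{0,z,\dots,nz\}
\]
survives with probability at least $1-\eps$. A \emph{seed at $x$} is the set $x+\Sigma$. Using words, the $L$-cloud of $\{x\}$ contains a seed at $x$ at time $1$ with probability at least some $c_\Sigma>0$, for all large $L$. Choose $m$ with $(1-c_\Sigma)^m\le\eps$. Then for any stopping time $\tau$,
\begin{equation}\label{wait}
\P\left[\begin{array}{c}\text{the $L$-cloud is nonempty at time $\tau+m$, but has}\\ \text{no seed at any of the times }\tau+1,\dots,\tau+m\end{array}\right]\le\eps .
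\end{equation}
When several seeds qualify for a choice, we select one by a fixed rule.

\begin{lemma}\label{local}
Fix a finite starting set and $\zeta\ge1$. With probability tending to $1$ as $L\to\infty$, the following hold up to time $2L^\zeta$. The $L$-cloud equals the cloud, and no chain started in the cloud moves more than $\sqrt L$ in time $2m$.
\end{lemma}

\begin{proof}
By \eqref{speed}, with probability tending to $1$ the cloud stays in $\Lambda_{L^{\zeta+1}}$ up to that time. Consider a mark at time $t$, and put $t_0=t-\sqrt L/(2V)$. Outside an event of probability $Ce^{-c\sqrt L}$, its backward chains stay within distance $\sqrt L$ of it down to time $t_0$, and it is decided from $t_0$. The two clouds then use the same relation at this mark. Both statements now follow from a union bound over a region of polynomial size, the second by \eqref{speed}.
\end{proof}

\section{Proof of Theorem \ref{main}}

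Until the final proof in this section we assume $\theta>0$. Fix a unit vector $u\in\RR^d$ with $u\cdot z\ne0$. Given a slope $v\in[-2V,2V]$, the \emph{height} of $(x,t)$ is
\[
h(x,t)=u\cdot x-vt .
\]
The \emph{width} of a set is the difference between its largest and smallest heights. It does not depend on $v$. We always choose $\eps$, and with it $\Sigma$ and $m$, before $L$. The symbol $o(1)$ refers to $L\to\infty$ and is uniform in $v$.

\begin{lemma}\label{exit}
There is $\zeta\ge1$ such that, for any fixed finite starting set, the probability is $o(1)$ that the cloud is nonempty and has $|h|<L$ throughout $[0,L^\zeta]$.
\end{lemma}

\begin{proof}
Say that $t$ \emph{works for $L$} if, for every $v$, the cloud of $\{0\}$ reaches $|h|\ge L$ by time $t$ with probability at least $\theta/2$. For each $v$, one of the two signs then has probability at least $\theta/4$. Restart four times, each time from the site where the level is reached. This shows that any site has a descendant at height difference at least $4L$ within time $4t$, with probability at least $q=(\theta/4)^4$.

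So in each period of length $4t$, a nonempty cloud confined to $|h|<2L$ leaves that region with conditional probability at least $q$. If $(1-q)^j\le\theta/2$, it follows that $4jt$ works for $2L$. Some $t$ works for $L=1$, by the same repetition of trials, since words create width $2$ in unit time with positive probability. Hence there is $\zeta$ such that $L^{\zeta-1}/4$ works for all large $L$. The probability in the lemma is then at most $(1-q)^{\lfloor L\rfloor}$.
\end{proof}

Say that a site \emph{germinates at scale $L$} if its $L$-cloud contains a seed at one of the times $1,\dots,m$, its heights having stayed until then within $2\sqrt L$ of the initial height. By \eqref{wait} and Lemma~\ref{local}, this has probability at least $\theta-\eps-o(1)\ge\theta/2$.

A \emph{step} is a rule that starts from $\Sigma$ at time $0$ and inspects marks up to a bounded stopping time $T$. It then either fails or returns a point $(x,T)$ such that an $L$-cloud of $\Sigma$ contains a seed at $x$ at time $T$. Its \emph{range} is a deterministic space-time set containing all marks that it may inspect. A \emph{walker} performs steps in succession, each translated so as to start from the seed returned by the previous one. Its steps are independent, and all its seeds lie in the original cloud.

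Set
\[
M=\lceil10^5/\theta^2\rceil,\qquad\kappa=20M^{-5},\qquad b_*=M^{-15}.
\]
For the $L$-cloud of $\Sigma$, let $\sigma$ be the first time that it has a site with $|h|\ge L$. Let $\omega$ be the first time that its width is at least $\kappa L$. Define
\[
b(L,v)=\P[\,\omega<\infty,\ \omega\le\sigma\,].
\]
We will use the following observation.
\begin{equation}\label{centre}
\begin{array}{c}\text{If $\omega<\infty$ and the $L$-cloud has a site with $|h|\le L/2$}\\ \text{at all times up to $\omega$, then $\omega\le\sigma$.}\end{array}
\end{equation}
Indeed, otherwise its width at time $\sigma<\omega$ would be at least $L/2$.

\begin{prop}\label{key}
If $\eps\le b_*/10$, then there are arbitrarily large $L$ such that $b(L,v)\ge b_*$ for some $v\in[-2V,2V]$.
\end{prop}

\begin{proof}
Suppose that $b(L,v)<b_*$ for all $L\ge L_0$ and all $v$. We may take $L_0$ as large as we like, and such that none of the scales $L_j=M^jL_0$ belongs to the countable set $u\cdot\Zd$.

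Let $p_\pm(L,v)$ be the probability that $\sigma<\omega$ and that the level reached at time $\sigma$ is $\pm L$. Call $(L,v)$ \emph{balanced} if both $p_+$ and $p_-$ exceed $1/4$.

The \emph{basic step at scale $L$} runs the $L$-cloud until $\min(\sigma,\omega,L^\zeta)$, and fails unless $\sigma<\omega$ and $\sigma\le L^\zeta$. It then returns the first seed present at one of the times $\sigma+1,\dots,\sigma+m$. It fails if there is none, or if during this wait some height differs by more than $2\kappa L$ from the level $\pm L$ that was reached. Its range lies in $\{|h|\le2L\}$. By \eqref{wait} and Lemmas~\ref{local} and \ref{exit}, it fails with probability at most $b_*+2\eps+o(1)\le2b_*$.

Let $X$ be the height returned, divided by $L$, with $X=0$ on failure, and put $\mu(L,v)=\E X$. On success, $|X|$ is within $2\kappa$ of $1$. Also $p_\pm\ge\P[\pm X>0]$. Consequently,
\begin{equation}\label{mu}
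|\mu(L,v)|\le M^{-4}\quad\Longrightarrow\quad(L,v)\text{ is balanced and }\operatorname{Var}X\ge1/2 ,
\end{equation}
while $\operatorname{Var}X\le2$ always. For a walker taking basic steps, write $W_j=X_1+\dots+X_j$. Here and below, the sequence is continued with independent copies of $X$ after a failure.

\medskip
\emph{Part 1: for each $k$ there is $v$ such that $(L_k,v)$ is balanced.}
The functions $p_\pm(L_k,\cdot)$ are lower semicontinuous. To see this, fix $v$. Almost surely no site has height exactly $\pm L_k$ at the time of a mark, and if $v=0$ this never happens at all. So on the event defining $p_+$, some height strictly exceeds $L_k$ at a time before $\omega$, and up to that time all heights are bounded away from $-L_k$. This persists for nearby slopes. The same applies to $p_-$.

The sets $\{p_+>1/4\}$ and $\{p_->1/4\}$ are thus open in $[-2V,2V]$. They cover this interval because $p_++p_-\ge1-2b_*$. By \eqref{speed}, the first contains $-2V$ and the second contains $2V$. Hence they intersect.

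\medskip
\emph{Part 2: if $(L_k,v)$ is balanced, then $|\mu(L_j,v)|\le M^{-4}$ for all $j\le k-5$.}
Let $L\ge L_0$ and $N\in\{M^5,\dots,M^9\}$, and suppose that $\mu=\mu(L,v)>M^{-4}$. Let a walker take $j_0=2NM^4$ basic steps at scale $L$. Some step fails with probability at most $2b_*j_0\le4M^{-2}$. By Kolmogorov's inequality,
\[
\P\Big[\max_{j\le j_0}|W_j-j\mu|\ge N/2\Big]\le8j_0/N^2\le16/M .
\]
Outside these two events, the $NL$-cloud of $\Sigma$ reaches height $NL$, and until then it always has a site of height at least $-(N/2+2)L$. So it cannot first exit at $-NL$ with width less than $\kappa NL$. Thus $p_-(NL,v)<1/4$. The case $\mu<-M^{-4}$ is the same with the signs reversed.

Balance at $NL$ therefore implies $|\mu(L,v)|\le M^{-4}$. By \eqref{mu} this implies balance at $L$, and the claim follows by downward induction.

\medskip
\emph{Part 3: separation.}
Let $L=M^5\ell$, where $\ell\ge L_0$ and $|\mu(\ell,v)|\le M^{-4}$. Take two sites whose heights differ by at least $\kappa L=20\ell$. We claim that the following has probability at least $\theta^2/(16M)$: the $\ell$-cloud of the pair reaches width $\kappa ML$, and until then it always has a site within $L$, in height, of one of the two starting points.

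Both sites germinate at scale $\ell$ with probability at least $\theta^2/4$, since these events use disjoint sets of marks. We then have two walkers, each with a current seed and a current time. Repeatedly let the walker whose current time is earlier take a basic step at scale $\ell$. Let $G_i$ be the difference between the heights of the current seeds after $i$ steps, divided by $\ell$, so that $G_0\ge19$. Let $I$ be the first $i$ such that
\[
G_i\le6,\qquad\text{or}\qquad G_i\ge20M+4,\qquad\text{or}\qquad i=M^4 .
\]

The current time of the walker that is behind in time always falls within the last move (step or germination) of the other walker. That move takes place within $4\ell$, in height, of the seed it produced. This has two consequences. First, while $G_i>6$, the next step inspects only marks that have not been inspected before. So each increment of $G$ is a fresh copy of $X$, multiplied by a sign determined by the earlier steps. Second, suppose that no step has failed and $G_I\ge20M+4$. Then the width is at least $20M\ell=\kappa ML$ at the earlier of the two current times. The confinement in the claim is automatic, because $(2M^4+4)\ell\le L$.

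We may assume $G_0<20M+4$. Up to time $M^4$, the process $G$ differs by at most $1$ from a martingale with the same initial value. The increments of this martingale have conditional variance at least $1/2$, and up to time $I$ it moves by at most $21M$. Optional stopping gives $\E I\le2(21M)^2$, so $\P[I=M^4]\le882M^{-2}$. It also gives
\[
18\le\E G_I\le6+21M\big(\P[\,G_I\ge20M+4\,]+882M^{-2}\big).
\]
Hence $\P[\,G_I\ge20M+4\,]\ge1/(2M)$. Some step fails with probability at most $2b_*M^4\le1/(4M)$, and the claim follows.

\medskip
\emph{Part 4: if $L=M^5\ell$ is as in Part 3 and also $|\mu(L,v)|\le M^{-4}$, then $b(ML,v)\ge2b(L,v)$.}
Let a walker take $j_1=\lceil M^2/1000\rceil$ basic steps at scale $L$. By Kolmogorov's inequality, with probability at least $1/2$ they all succeed and $|W_j|\le M/4$ for all $j\le j_1$. For $0\le j<j_1$, let $E_j$ be the event that
\begin{itemize}
\item[--] the first $j$ steps succeed, and $|W_i|\le M/4$ for all $i\le j$;
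\item[--] the $L$-cloud of the resulting seed has $\omega<\infty$ and $\omega\le\sigma$;
\item[--] its two extreme sites at time $\omega$ separate as in Part 3.
\end{itemize}
The second condition makes step $j+1$ fail, so the events $E_j$ are disjoint. On $E_j$, the $ML$-cloud of $\Sigma$ reaches width $\kappa ML$. Until then it always has a site with $|h|\le(M/4+3)L\le ML/2$. By \eqref{centre},
\[
b(ML,v)\ge\sum_{j<j_1}\P[E_j]\ge\frac{M^2}{1000}\cdot\frac12\cdot b(L,v)\cdot\frac{\theta^2}{16M}\ge2b(L,v).
\]

\medskip
\emph{Part 5: conclusion.}
With positive probability, words extend the $L_5$-cloud of $\Sigma$ in the direction $z$ to width $\kappa L_5$ during $[0,1]$, while the origin stays in it. By \eqref{centre}, there is thus $b_0>0$ with $b(L_5,v)\ge b_0$ for all $v\in[-2V,2V]$. For large $k$, take $v$ from Part 1. Parts 2 and 4 give $b(L_{k-4},v)\ge2^{k-9}b_0$, which is impossible for large $k$.
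\end{proof}

We next compare with oriented percolation. We do this in a form that can be used again in Section~4. Distances after applying $\Phi$ below are taken in the maximum norm.

\begin{lemma}\label{blocks}
For integers $d'\ge1$, $D\ge2$ and for $\eta>0$, there are $J$ and $\eps_0>0$ with the following property. Let $\Phi(x,t)=(\phi(x,t),t/K)$, where $K>0$ and $\phi:\RR^d\times\RR\to\RR^{d'}$ is linear. Suppose that we have at most $D$ kinds of steps, and that:
\begin{itemize}
\item[(i)] each fails with probability at most $\eps_0$;
\item[(ii)] their ranges and returned points lie in $\Phi^{-1}([-D,D]^{d'}\times[0,2])$;
\item[(iii)] for kind $i$, the $\Phi$-image of the returned point, set to $0$ on failure, has mean $t_i(w_i,1)$, where $t_i\ge1/D$ and the convex hull of the $w_i$ contains $[-3,3]^{d'}$.
\end{itemize}
Fix distinct $f,f'\in\{-2,\dots,2\}$. Call $(i,j)\in\N^2$ \emph{occupied} if the cloud of $\Sigma$ contains a seed at a space-time point whose $\Phi$-image is within $J/10$ of
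\[
P_{i,j}=J\big((if+jf')e_1,\ i+j\big).
\]
Then each $(l,l)$ is occupied with probability at least $1-\eta$. Also, with probability at least $1-\eta$, every generation $\{i+j=g\}$ contains an occupied site. Both statements remain true under $\P_{r'}$ for all $r'$ near $r$.
\end{lemma}

\begin{proof}
Suppose that we have a seed within $J/10$ of $P_{i,j}$. To reach $P_{i+1,j}$ or $P_{i,j+1}$ we need a displacement $(y,s)$ with $|y|_\infty\le2.1J$ and $0.9J\le s\le1.1J$. By (iii), $(y,s)=\sum_ka_kt_k(w_k,1)$ with $a_k\ge0$ and $\sum_ka_k\le2DJ$. To \emph{try} the edge, perform $\lfloor a_k\rfloor$ steps of kind $k$, for each $k$ in turn. The edge is \emph{open} if they all succeed and the last seed is within $J/10$ of the target. Otherwise it is \emph{closed}. We give up, and declare it closed, once the time window of the target has passed.

By Chebyshev's inequality, for large $J$ a tried edge is closed with conditional probability at most
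\[
q=2DJ\eps_0+C(d',D)/J .
\]
We can make $q$ as small as we wish by choosing first $J$ and then $\eps_0$. By \eqref{speed}, a step is determined with high probability by the marks in a bounded region, uniformly for $r'$ near $r$. The law of its outcome is therefore continuous in $r'$ in total variation. So the bound holds with $2q$ in place of $q$ for all $r'$ near $r$. The rest of the proof applies to any such $r'$.

Start from $\Sigma$ at $(0,0)$. Whenever a site is first reached by an open edge, try both its outgoing edges from the seed obtained. Edges that are never tried are declared open. Every site joined to $(0,0)$ by an open oriented path is then occupied.

Condition on all marks up to time $(g-\frac12)JK$. The edges leaving generations up to $g-2$ have been settled, and the starting seeds of generation $g-1$ are known. The state of an edge leaving a site $(i,j)$ of generation $g$ depends only on its own trial and on the trials of the edges into $(i,j)$. These use only marks whose $\phi$-value is within $4D^2J$ of that of $P_{i,j}$. So edges of generation $g$ whose indices $i$ differ by at least $9D^2$ are conditionally independent, and each is closed with conditional probability at most $2q$. Split the edges according to the parity of the generation, the direction, and $i$ modulo $9D^2$. We find that every finite set $F$ of edges satisfies
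\[
\P_{r'}[\,\text{all edges of $F$ are closed}\,]\le\tilde q^{\,|F|},\qquad\tilde q=(2q)^{1/(36D^2)} .
\]

We finish with the usual contour argument \cite{Durrett}. Suppose that $(l,l)$ is not reached. Then a self-avoiding dual path crosses $[0,l]^2$ from the left or top side to the bottom or right side, and each of its eastward and southward moves crosses a closed edge. At least half of its moves are of these two types. If it has $k$ moves, there are at most $2k$ possible starting points. The probability is thus at most $\sum_{k\ge1}2k\,3^k\tilde q^{\,k/2}$, which is less than $\eta$ for small $q$. Letting $l\to\infty$ gives the statement about generations.
\end{proof}

\begin{lemma}\label{two}
There is $D$, depending only on $\theta$, with the following property. For every $\eps_0>0$ there are a seed $\Sigma$ and two kinds of steps satisfying {\rm(i)--(iii)} with $d'=1$ and $\phi(x,t)=c_1(u\cdot x-v_1t)$, for some $c_1>0$ and $v_1\in\RR$.
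\end{lemma}

\begin{proof}
Take $\eps\le\eps_0/3$ small in terms of $\theta$. Then take a large $L$ and a slope $v$ with $b(L,v)\ge b_*$. Let
\[
K=\min\{t:\ \P[\,\omega\le\sigma,\ \omega\le t\,]\ge b_*/2\},\qquad\tau=\min(\sigma,\omega,K).
\]
Then $\P[\tau=\omega]\ge b_*/2$ and $\P[\tau=K]\ge b_*/2$. We have $K\le L^\zeta$ by Lemmas~\ref{local} and \ref{exit}, and $K\to\infty$ as $L\to\infty$ by \eqref{speed}.

Let $h^+$ and $h^-$ be the largest and smallest heights in the $L$-cloud at time $\tau$. The step $+$ returns the first seed of height at least $h^+-2\sqrt L$ present at one of the times $\tau+1,\dots,\tau+m$. If there is none, it returns the first seed of any height present at one of the times $\tau+m+1,\dots,\tau+2m$. It fails if that does not exist either, or as soon as the cloud reaches $|h|\ge3L/2$. The step $-$ is defined in the same way, but looks first for a seed of height at most $h^-+2\sqrt L$. Both ranges lie in $\{|h|\le2L,\ 0\le t\le2K\}$. Let $X^\pm$ be the returned heights divided by $L$, set to $0$ on failure.

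Let $E$ be the event that the cloud survives, that the conclusions of Lemma~\ref{local} hold, and that the $L$-cloud has a seed in the second time window. Then $\P[E]\ge1-3\eps$. On $E$ both steps succeed, and all heights during $[\tau,\tau+2m]$ lie in $[h^--2\sqrt L,\,h^++2\sqrt L]$. It follows that $X^+\ge X^--4/\sqrt L$ on $E$. This is clear if either step uses the first window, and otherwise $X^+=X^-$.

On $\{\tau=\omega\}$, both extreme sites germinate with conditional probability at least $\theta^2/4$. If they do and $E$ occurs, then $X^+-X^-\ge\kappa-4/\sqrt L$. Therefore
\[
\E X^+-\E X^-\ge\kappa\,(b_*\theta^2/8-3\eps)-4/\sqrt L-12\eps\ge\kappa b_*\theta^2/10 .
\]

Let $t_\pm$ be the means of the returned times divided by $K$, again with the value $0$ on failure. Then $t_\pm=\E\tau/K+O(\eps)+o(1)$, and $b_*/2\le\E\tau/K\le1$. For small $\eps$ and large $L$, the numbers $s_\pm=\E X^\pm/t_\pm$ therefore satisfy
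\[
t_\pm\ge b_*/3,\qquad|s_\pm|\le5/b_*,\qquad s_+-s_-\ge\kappa b_*\theta^2/20 .
\]
Put
\[
\phi(x,t)=\frac6{s_+-s_-}\left(\frac{h(x,t)}L-\frac{s_++s_-}2\cdot\frac tK\right).
\]
The mean vectors in (iii) are $t_\pm(\pm3,1)$, and $|\phi|$ is bounded on the ranges by a constant depending only on $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (a) was proved in Section~2. For fixed $t$, the probability $\P_{r'}[\,C_t^{\beta,A}\ne\emptyset\,]$ is continuous in $r'$, by \eqref{speed} and approximation in bounded regions. These probabilities decrease to $\alpha_{r'}(\beta,A)$, which is thus upper semicontinuous. This proves (b) if $\theta=0$.

Let $\theta>0$ and $\eta>0$. By Lemmas~\ref{blocks} and \ref{two}, there is a seed $\Sigma$ whose cloud survives with $\P_{r'}$-probability at least $1-\eta$ for all $r'$ near $r$. Under $\P_r$, words ensure that $C^{\beta,A}$ contains a seed at some integer time, almost surely on survival. Choose $t$ such that it does so by time $t$ with probability more than $\alpha_r(\beta,A)-\eta$. This last inequality persists for $r'$ near $r$. Restarting from the first such seed gives
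\[
\alpha_{r'}(\beta,A)\ge(1-\eta)(\alpha_r(\beta,A)-\eta),
\]
which proves lower semicontinuity.
\end{proof}

\section{Proofs of Theorems \ref{cc} and \ref{equiv}}

In this section $\pm e_1,\dots,\pm e_d$ are growth vectors, so words can produce any finite set from any site. The plan is the familiar one of combining a local survival estimate with a look backwards in time; compare \cite[Section~I.2]{Liggett}.

\begin{lemma}\label{near}
If $\theta>0$, there is $w\in\RR^d$, equal to $0$ in the symmetric case, with the following property. For every $\eta>0$ there are a finite set $\Sigma$ and $N$ such that
\[
\P[\,\xi_t(\Sigma)\text{ has a site within distance $N$ of }wt\,]\ge1-\eta\qquad\forall t\ge0 .
\]
\end{lemma}

\begin{proof}
For a unit vector $u$, let $\mathcal H(u,a)$ be the set of trajectories $\{A_t\}$ with $\liminf_{t}t^{-1}\max_{x\in A_t}u\cdot x\ge a$. Put
\[
s(u)=\sup\{a:\ \P[\,\xi(\{0\})\in\mathcal H(u,a)\,]>0\}\le V .
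\]
Because of words, any finite nonempty starting set gives the same value. By Lemma~\ref{transfer}, so does the true process started from $\pi\times\delta_{\{0\}}$. In the symmetric case, therefore, $s(u)=s(-u)$.

Apply Lemma~\ref{two}, with a coordinate vector $z$ such that $u\cdot z\ne0$. Then apply Lemma~\ref{blocks} with $\eta=1/2$ and $(f,f')=(1,2)$. With positive probability, for every $g$ the cloud has a seed with $\phi\ge(g-\frac1{10})J$ at a time within $JK/10$ of $gJK$. By \eqref{speed} and the Borel--Cantelli lemma, chains started in the cloud near time $t$ move only $o(t)$ in bounded time. So $s(u)\ge v_1+1/(c_1K)$. The choice $(f,f')=(-1,-2)$ gives $s(-u)\ge-v_1+1/(c_1K)$. Hence $s(u)+s(-u)>0$ for every $u$.

Choose $a_u<s(u)$ with $c_u=a_u+a_{-u}>0$, and with $a_u=a_{-u}$ in the symmetric case. Choose a finite set $U=-U$ of unit vectors such that the open balls with centers $u\in U$ and radii $c_u/(8V)$ cover the unit sphere.

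Fix $\eps>0$. By ergodicity we can take $\Sigma$ so large that, for each $u\in U$, its cloud lies in $\mathcal H(u,a)$ for some $a>a_u$ with probability at least $1-\eps$. Choose $m$ as before, and a large $K$. The step of kind $u$ runs the $K$-cloud. It returns the first seed at a site $x$ with $u\cdot x\ge a_uK$ present at one of the times $K+1,\dots,K+m$. It fails if there is none, or as soon as the cloud leaves the ball of radius $2VK$. By Lemma~\ref{local} and the argument for \eqref{wait}, it fails with probability at most $4\eps$ for large $K$. Let $w_u$ be the mean returned site divided by the mean returned time. Then $|w_u|\le2V$, and $u\cdot w_u\ge a_u-\eps$ for large $K$.

Let $\eps\to0$ along a sequence for which each $w_u$ converges, say to $\bar w_u$. Every unit vector $u'$ is within $c_u/(8V)$ of some $u\in U$, and then $u'\cdot(\bar w_u-\bar w_{-u})\ge c_u/2>0$. The convex hull of the $\bar w_u$ thus has an interior point $w$. In the symmetric case $u'\cdot\bar w_u\ge c_u/4>0$, so we can take $w=0$.

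There is now $\rho>0$ such that, far enough along the sequence, the convex hull of the $w_u$ contains $w+[-3\rho,3\rho]^d$. Lemma~\ref{blocks} applies with $\phi(x,t)=(x-wt)/(\rho K)$ and with $D$ independent of $\eps$. Take $(f,f')=(-1,1)$. For each $l$, with probability at least $1-\eta/2$ the cloud has a seed within a fixed space-time distance of $2lJK(w,1)$. Given $t$, take the first $l$ for which the time of such a seed must exceed $t$. Follow the seed back to time $t$ and use \eqref{speed}.
\end{proof}

By (H1), starting the background at time $s\to-\infty$ gives a stationary background $\{B_t\}_{t\in\RR}$. Let $\bar C_t$ be the set of sites reached at time $t$, in this background, by infection paths from arbitrarily early times. Then $(B_t,\bar C_t)$ has law $\bar\nu$. For all $\beta$ and $A$, uniformly in $x$,
\begin{equation}\label{upper}
\P[\,B_t^\beta(x)\ne B_t(x)\,]\to0,\qquad\P[\,x\in C_t^{\beta,A}\setminus\bar C_t\,]\to0\qquad\text{as }t\to\infty .
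\end{equation}
The first statement is (H1). For the second, fix $k$. With probability tending to $1$, all infection marks met by backward chains from $(x,t)$ within time $k$ are decided from $0$. If $x\in C_t^{\beta,A}$, there is then a path of duration $k$ to $(x,t)$ in the stationary background. The probability that such a path exists while $x\notin\bar C_t$ tends to $0$ as $k\to\infty$.

The next lemma takes the place of a dual process, which need not belong to our class.

\begin{lemma}\label{back}
Fix $N$. Almost surely on $\{0\in\bar C_0\}$, there are $k\in\N$ and $y\in\Zd$ such that $0\in\xi_{-k,0}(\{y'\})$ for all $y'\in y+\Lambda_N$.
\end{lemma}

\begin{proof}
Let $H$ be a large integer. Let $A_j$ be the event that some path from time $-j$ to $(0,0)$ uses only the relations $\Gamma^{-j-H}$. We first show that, almost surely on $\{0\in\bar C_0\}$, infinitely many $A_j$ occur.

For a site $x$ and integers $a<a'$, let $U(x,a,a')$ be the event that some infection mark at $x$ during $(a'-1,a']$ is undecided from $a$. It depends only on the marks in the time interval $(a,a']$, and it has probability at most $Ce^{-c(a'-a)}$. By \eqref{count}, almost surely for all large $k$, every backward chain from $(0,0)$ meets at most $Ck$ marks within time $2k$.

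Take such a $k\ge H$. Suppose that $0\in\bar C_0$ but that none of $A_k,\dots,A_{2k}$ occurs, and fix an infection path from time $-2k$ to $(0,0)$. For each $j\in[k,2k]$, the path meets an infection mark $(x,t)$ with $t>-j$ that is undecided from $-j-H$. So $U(x,-j-H,\lceil t\rceil)$ occurs. The intervals $(-j-H,\lceil t\rceil]$ lie in $(-3k,0]$, have length more than $H$, and cover a set of length at least $k$. Some disjoint subfamily of them has total length at least $k/2$. It has $q\le3k/H$ members. List the associated sites in order of time as $x_1,\dots,x_q$, and put $x_{q+1}=0$. They lie along the path, so $\sum_i|x_{i+1}-x_i|_1\le Ck$.

For given $q$, the number of choices of such intervals and sites is at most
\[
\binom{3k+1}{q}^{2}\,2^{dq}\binom{\lceil Ck\rceil+dq}{dq}.
\]
For each choice the $q$ events are independent, since their time intervals are disjoint. They all occur with probability at most $C^qe^{-ck/2}$. If $H$ is large enough, the sum over all choices and all $q\le3k/H$ is at most $Ce^{-ck/4}$. The Borel--Cantelli lemma proves the claim.

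The event $A_j$ is determined by the background marks and by the infection marks after time $-j$. Condition on these, and on $A_j$ let $y$ be the starting site of a path as in its definition. With a fixed positive probability no infection mark touches $y$ during $(-j-H,-j]$, and then $0\in\xi_{-j-H,0}(\{y\})$. Apply the conditional Borel--Cantelli lemma along the residue classes modulo $H$. Almost surely on $\{0\in\bar C_0\}$, there are infinitely many $j$ such that $0\in\xi_{-j,0}(\{y\})$ for some $y$.

For given $j$, this last event depends only on the marks after time $-j$. When it occurs, there is a fixed positive conditional probability that words during $(-j-1,-j]$ connect every site of $y+\Lambda_N$ to $y$. A second use of the conditional Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cc}]
Lemma~\ref{near} and \eqref{upper} show that $\bar\nu\ne\pi\times\delta_\emptyset$. Fix $\beta$ and $A$, and write $C_t=C_t^{\beta,A}$. Let $\eta>0$, and take $\Sigma$ and $N$ from Lemma~\ref{near}. We claim that for every $y\in\Zd$,
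\begin{equation}\label{present}
\limsup_{t\to\infty}\P\big[\,C_t\ne\emptyset,\ C_t\cap(y+\lfloor wt\rfloor+\Lambda_{N+2})=\emptyset\,\big]\le2\eta .
\end{equation}

Almost surely on survival, $C_t$ contains a translate of $\Sigma$ at some integer time. Restart from the first one. By Lemma~\ref{near} and Fatou's lemma, with conditional probability at least $1-\eta$ the distance from $C_t$ to $wt$ is bounded along an infinite sequence of integer times. In that case, words almost surely produce an integer time $\tau$ with $C_\tau\supseteq y+\lfloor w\tau\rfloor+\Sigma$. Applying Lemma~\ref{near} from the first such $\tau$ gives \eqref{present}.

Apply Lemma~\ref{back} with $N+2$. Let $E_{k,y}$ be the event that $k$ is the least integer with the property in that lemma, and that $y$ is the first suitable site in a fixed order. These events are disjoint, and $E_{k,y}$ depends only on the marks in $(-k,0]$. Finitely many of them cover $\{0\in\bar C_0\}$ up to probability $\eta$.

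Fix $x$, put $x_t=x+\lfloor wt\rfloor$, and translate these events to the point $(x_t,t)$. The translate of $E_{k,y}$ is independent of $C_{t-k}$. If it occurs and $C_{t-k}$ meets $x_t+y+\Lambda_{N+2}$, then $x_t\in C_t$. The vector $x_t+y-\lfloor w(t-k)\rfloor$ takes only finitely many values, so \eqref{present} gives
\[
\limsup_{t\to\infty}\P[\,C_t\ne\emptyset,\ x_t\in\bar C_t\setminus C_t\,]\le3\eta .
\]
Since $\eta$ is arbitrary, we can combine this with \eqref{upper}. With probability tending to $1$, on any fixed finite window around $\lfloor wt\rfloor$, the pair $(B_t^\beta,C_t)$ equals $(B_t,\bar C_t)$ if the infection survives and $(B_t,\emptyset)$ if it does not.

Finally, the survival event can be approximated by events depending on the marks before a fixed time. The restriction of $(B_t,\bar C_t)$ to the window can be approximated by functions of the marks in $(t-k,t]$, uniformly in $t$. The two are thus asymptotically independent, and \eqref{limit} follows.
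\end{proof}

\begin{proof}[Proof of Theorem \ref{equiv}]
Reverse time in the stationary background and transpose all the relations. By assumption, the resulting process $\hat C$ belongs to our class, after enlarging $R$ if necessary. It satisfies (H1), and $\pm e_1,\dots,\pm e_d$ are growth vectors for it. Reading paths backwards gives, with stationary backgrounds,
\[
\P[\,C_t^{A}\cap A'\ne\emptyset\,]=\P[\,\hat C_t^{A'}\cap A\ne\emptyset\,].
\]
So each of the two processes survives if and only if the other has a nontrivial upper invariant measure.

Suppose that $\bar\nu$ is nontrivial. Then $\hat C$ survives, so its upper invariant measure is nontrivial by Theorem~\ref{cc}, and hence $C$ survives. The converse is part of Theorem~\ref{cc}. If the process dies out, then $\bar C_t=\emptyset$ almost surely, and \eqref{upper} gives convergence to $\pi\times\delta_\emptyset$, which equals \eqref{limit}.
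\end{proof}

Two questions are not settled by these arguments. Is the hypothesis on the time reversal in Theorem~\ref{equiv} superfluous? And does the critical process still die out if the background is ergodic but mixes slowly, or if it is frozen in an i.i.d.\ configuration? Our restarts use the fact that the environment forgets its past quickly, so the second question needs a different idea.

\begin{thebibliography}{99}

\bibitem{BGra}
C.~Bezuidenhout and L.~Gray, \emph{Critical attractive spin systems}, Ann. Probab. \textbf{22} (1994), 1160--1194.

\bibitem{BGri}
C.~Bezuidenhout and G.~Grimmett, \emph{The critical contact process dies out}, Ann. Probab. \textbf{18} (1990), 1462--1482.

\bibitem{BHR}
J.~Blath, F.~Hermann, and M.~Reitmeier, \emph{The contact process with switching}, arXiv:2205.07275.

\bibitem{Broman}
E.~I. Broman, \emph{Stochastic domination for a hidden Markov chain with applications to the contact process in a randomly evolving environment}, Ann. Probab. \textbf{35} (2007), 2263--2293.

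\bibitem{CS}
C.~Campailla and J.~M. Swart, \emph{Equivalence of finite and infinite survival and sharpness of the phase transition for additive particle systems}, arXiv:2611.11441.

\bibitem{Durrett}
R.~Durrett, \emph{Oriented percolation in two dimensions}, Ann. Probab. \textbf{12} (1984), 999--1040.

\bibitem{Harris}
T.~E. Harris, \emph{Contact interactions on a lattice}, Ann. Probab. \textbf{2} (1974), 969--988.

\bibitem{Liggett}
T.~M. Liggett, \emph{Stochastic interacting systems: contact, voter and exclusion processes}, Springer, 1999.

\bibitem{MMS}
R.~Marchand, I.~Marcovici, and P.~Siest, \emph{Richardson's model and the contact process with stirring: long time behavior}, arXiv:2504.03627.

\bibitem{RS}
M.~Reitmeier and M.~Seiler, \emph{Shape theorem for the contact process in a dynamical random environment}, arXiv:2508.16330.

\bibitem{Rem}
D.~Remenik, \emph{The contact process in a dynamic random environment}, Ann. Appl. Probab. \textbf{18} (2008), 2392--2420.

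\bibitem{SS}
M.~Seiler and A.~Sturm, \emph{Contact process in an evolving random environment}, arXiv:2203.16270.

\bibitem{SW}
J.~E. Steif and M.~Warfheimer, \emph{The critical contact process in a randomly evolving environment dies out}, arXiv:0711.1258.

\bibitem{SunS}
R.~Sun and J.~M. Swart, \emph{The Brownian net}, Ann. Probab. \textbf{36} (2008), 1153--1208.

\end{thebibliography}

\end{document}
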